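\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{A Holonomy Theorem for Hilbert Manifolds and the Classification of Riemannian Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
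\newcommand{\fA}{\mathfrak A}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\hV}{\widehat V}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spann}{span}

\begin{document}
\maketitle

\begin{abstract}
We extend the classifications of M.~Berger and \'E.~Cartan to Riemannian manifolds modelled on Hilbert spaces. An irreducible infinite-dimensional Riemannian manifold with tangent space $V$ is locally symmetric, or the strong closure of its restricted holonomy group is $O(V)$, $U(V)$, $\Sp(V)$ or $\Sp(V)\Sp(1)$. Every 1-connected Riemannian symmetric space is the product of a flat space and of two spaces with nonnegative and nonpositive curvature operator, respectively. This answers a question of B.~Duchesne and completes the classification of the separable 1-connected Riemannian symmetric spaces.
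\end{abstract}

\section{Introduction}

A \emph{Riemannian manifold} is, in this paper, a connected smooth Hilbert manifold with a smooth metric that defines the topology of each tangent space. It is a \emph{Riemannian symmetric space} if each point is fixed by an isometry with differential $-\id$. The curvature tensor then makes each tangent space a Banach--Lie triple system whose operators $[x,y,\cdot]$ are skew-adjoint. We call such Lie triple systems \emph{Riemannian}.

The Lie theory of Banach symmetric spaces in the sense of O.~Loos (cf.\ \cite{Loo69}) was developed by M.~Klotz. A 1-connected symmetric space is determined by its Lie triple system (cf.\ \cite{Klo09}), and a Lie triple system belongs to a symmetric space exactly when its period group is discrete (cf.\ \cite{Klo10}). This leaves the problem of finding the Lie triple systems themselves. We solve it in the Riemannian case, together with the larger problem of finding the holonomy groups of Riemannian manifolds.

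In finite dimensions, the answers are Cartan's list of symmetric spaces (cf.\ \cite{Hel01}) and Berger's list of holonomy groups (cf.\ \cite{Ber55}). J.~Simons \cite{Sim62} and C.~Olmos \cite{Olm05} gave direct proofs that an irreducible manifold is locally symmetric if its holonomy group is not transitive on the unit sphere. The classical arguments use the Killing form, highest weights or the compactness of the holonomy group, none of which is available on a Hilbert space.

In infinite dimensions, W.~Kaup \cite{Kau81} classified the Hermitian symmetric spaces. Building on the $L^*$-algebras of J.~R.~Schue (cf.\ \cite{Sch60} and \cite{Har72}), B.~Duchesne \cite{Duc15} classified the separable 1-connected Riemannian symmetric spaces whose curvature operator has a fixed sign. He asked whether the tangent space of an arbitrary Riemannian symmetric space splits into a flat part and two parts with curvature operators of fixed sign, and pointed out that this would complete the classification (cf.\ \cite[Sec.~1.1]{Duc15}). The question was left open there even for spaces of nonpositive sectional curvature. Concerning holonomy, there are infinite-dimensional versions of the Ambrose--Singer Theorem (cf.\ \cite{Mag04}), but we know of no counterpart of Berger's list.

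Our first main result is such a list (Theorem~\ref{th:holonomy}). Let $M$ be an infinite-dimensional Riemannian manifold whose restricted holonomy group acts irreducibly on a tangent space $V$. Then $M$ is locally symmetric, or the closure of this group in the strong operator topology is one of
$$O(V),\qquad U(V),\qquad \Sp(V),\qquad \Sp(V)\Sp(1).$$
All four groups occur. We assume neither separability nor completeness, and no compactness property of the curvature. Only the strong closure is determined, which is the reason why no special unitary group appears.

Our second main result is a positive answer to Duchesne's question, for Hilbert spaces of any dimension (Theorem~\ref{th:splitting}). It follows that every separable 1-connected Riemannian symmetric space is a Hilbert product of a flat space, of finite-dimensional irreducible spaces and of classical spaces of Hilbert--Schmidt type (Theorem~\ref{th:cartan}).

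The idea behind both proofs is to pass to an ultrapower. There, approximate eigenvalues are eigenvalues, so that top eigenspaces can take the place of highest root spaces. For a Lie triple system, we find in such a space an extremal element of the complexified standard embedding. A theorem of Cohen, Steinbach, Ushirobira and Wales \cite{CSUW01} then produces enough finite-dimensional subsystems. For holonomy, we first prove Simons' theorem without averaging, using his commuting Jacobi operators and, as Olmos does, the normal spaces of orbits. In the remaining transitive case, we construct four commuting copies of $\fsl_2(\CC)$ in the complexified holonomy algebra. They yield a block decomposition to which the Bicommutant Theorem applies.

\tableofcontents

\section{Basic Concepts and Notation}

\subsection{Terminology for Operators and Lie Algebras}\label{sec:terminology}

Throughout, $V$ is a real Hilbert space, and bounded operators on $V$ are extended to its complexification $V_\CC$. The words \emph{weak} and \emph{strong} refer to the operator topologies. A linear space of operators has the same closure in both. Since multiplication is separately weakly continuous, the weak closure of a Lie algebra of operators is a Lie algebra.

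A $*$-invariant set of operators on $V$ is \emph{irreducible} if $0$ and $V$ are its only closed invariant subspaces. Its commutant $\DD$ is then isomorphic to $\RR$, $\CC$ or $\HH$, with $*$ as conjugation. For such an algebra $\DD$, let $B_\DD(V)$ be the algebra of bounded operators commuting with $\DD$, and $\fu_\DD(V)$ its skew-adjoint part. In the three cases, we write $\fo(V)$, $\fu(V)$, $\fsp(V)$ for $\fu_\DD(V)$ and $O(V)$, $U(V)$, $\Sp(V)$ for the unitary group of $B_\DD(V)$. Further, $\Sp(1)$ is the unit sphere of $\HH$ and $\fsp(1):=\Imag\HH$. We call a subalgebra $\fh\leq\fo(V)$ \emph{transitive} if $\fh x$ is dense in $x^\perp$ for each $x\neq0$. A transitive subalgebra is irreducible.

Let $(e,h,f)$ be an $\fsl_2$-triple of bounded operators on a complex Banach space. Because of $[h,e^k]=2ke^k$, the operator $e$ is nilpotent. Hence the space is an algebraic direct sum of simple $\fsl_2(\CC)$-modules of bounded finite dimension. In particular, if an $\fsl_2$-triple in a complex Banach--Lie algebra $\fg$ satisfies $(\ad e)^3=0$, then the eigenvalues of $\ad h$ lie in $\{0,\pm1,\pm2\}$ and
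\begin{equation}\label{eqn:peirce}
[e,[e,\fg]]\ =\ \ker(\ad h-2).
\end{equation}

A non-zero element $e$ of a complex Lie algebra $\fg$ is called \emph{extremal} if $[e,[e,\fg]]\subseteq\CC e$. In a finite-dimensional simple complex Lie algebra, the extremal elements are the long root elements (cf.\ \cite[Prop.~3.3]{CSUW01}), and they form one orbit under inner automorphisms. The following theorem rests on work of Zel'manov and Kostrikin.

\begin{theorem}[{cf.\ \cite[Th.~4.1]{CSUW01}}]\label{th:CSUW}
A complex Lie algebra that is generated by finitely many extremal elements is finite-dimensional.
\end{theorem}

\subsection{Curvature Systems and Riemannian Lie Triple Systems}

A \emph{curvature tensor} on $V$ is a bounded skew-symmetric bilinear map $P\colon V\times V\to\fo(V)$ that satisfies the Bianchi identity $P(x,y)z+P(y,z)x+P(z,x)y=0$. We write $P(x,y,z,w):=\langle P(x,y)z,w\rangle$ and recall the pair symmetry $P(x,y,z,w)=P(z,w,x,y)$. The Lie algebra $\fo(V)$ acts on curvature tensors by
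\begin{equation}\label{eqn:action}
(A.P)(x,y)\ :=\ [A,P(x,y)]-P(Ax,y)-P(x,Ay),
\end{equation}
i.e., by $(A.P)(x_1,\dots,x_4)=-\sum_iP(\dots,Ax_i,\dots)$. The following is a variant of the holonomy systems of \cite{Sim62}.

\begin{definition}
A \emph{curvature system} on $V$ is a linear space $\cR$ of curvature tensors that is invariant under
$$\fa\ :=\ \fa(\cR)\ :=\ \spann\{P(x,y)\colon P\in\cR,\ x,y\in V\}.$$
By (\ref{eqn:action}), $\fa$ is a Lie algebra. Its weak closure $\fh$ is the \emph{holonomy algebra} of $\cR$. We call $\cR$ \emph{irreducible} if $\cR\neq0$ and $\fa$ is irreducible, and \emph{symmetric} if $\fa.\cR=0$.
\end{definition}

A \emph{Riemannian Lie triple system} is a pair $(V,R)$, where $R$ is a curvature tensor with $R(x,y).R=0$ for all $x,y$. Equivalently, $R(x,y)z$ and $-R(x,y)z$ are Lie triple brackets. We regard it as the symmetric curvature system $\RR R$. The self-adjoint operators $J_x:=R(\cdot,x)x$ are its \emph{Jacobi operators}. We write $R\geq0$ if the curvature operator is nonnegative, i.e., if $\sum_{i,j}R(x_i,y_i,y_j,x_j)\geq0$ for all finite families $(x_i,y_i)$, and define $R\leq0$ accordingly. Note that $R\geq0$ implies $J_x\geq0$ for all $x$.

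Let $\cR$ be a curvature system. By pair symmetry, the \emph{normal space} at $x\in V$ satisfies
\begin{equation}\label{eqn:normal}
N_x\ :=\ (\fa x)^\perp\ =\ \{y\in V\colon P(x,y)=0\text{ for all }P\in\cR\}.
\end{equation}
If $X\subseteq V$ is closed and $\fa$-invariant, then (\ref{eqn:normal}) gives $P(X,X^\perp)=0$, and the Bianchi identity gives $P(X,X)X^\perp=0$. Thus each $P\in\cR$ is the direct sum of its restrictions to $X$ and $X^\perp$. The restrictions to $X$ form a curvature system $\cR|_X$. We identify $\fa(\cR|_X)=\fa|_X$ with the span of all $P(X,X)$, and call $X$ irreducible if $\cR|_X$ is.

\begin{lemma}\label{lem:deRham}
The space $V$ is the Hilbert sum of $V_0:=\{x\colon\fa x=0\}$ and of irreducible invariant subspaces.
\end{lemma}
\begin{proof}
Choose a maximal orthogonal family of irreducible subspaces of $V_0^\perp$, and let $Y$ be its orthogonal complement in $V_0^\perp$. Every non-zero closed invariant subspace of $Y$ is the orthogonal sum of two such subspaces. Given $x\in Y$ and $\varepsilon>0$, it therefore contains one onto which $x$ has a projection of norm less than $\varepsilon$. By Zorn's Lemma, $Y$ is a Hilbert sum of invariant subspaces whose projections $p_i$ satisfy $\|p_ix\|<\varepsilon$. Hence
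$$|P(x,y,z,w)|\ \leq\ \sum_i|P(p_ix,p_iy,p_iz,p_iw)|\ \leq\ \varepsilon\|P\|\,\|y\|\,\|z\|\,\|w\|$$
for all $P\in\cR$. It follows that $x\in V_0$, so that $Y=0$.
\end{proof}

\subsection{Ultrapowers and Hulls}\label{sec:hull}

Fix a free ultrafilter $\omega$ on $\NN$. The \emph{ultrapower} $X^\omega$ of a normed space $X$ is the Banach space of bounded sequences $(x_n)$ in $X$ modulo those with $\lim_\omega\|x_n\|=0$ (cf.\ \cite{Hei80}). It contains $X$ via the constant sequences. A polynomial map between ultrapowers is \emph{internal} if it is induced by a bounded sequence of continuous real polynomial maps of bounded degree. We shall use the following property under the name \emph{saturation}:
\begin{quote}
If $f_1,\dots,f_m$ are internal and $\sum_j\|f_j\|$ has infimum $0$ on the unit sphere of $X^\omega$, then the $f_j$ have a common zero on this sphere.
\end{quote}
Indeed, if $f_j$ is induced by $(f_{j,n})_n$, choose for the $n$-th entry a unit vector at which $\sum_j\|f_{j,n}\|$ is within $1/n$ of its infimum.

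Let $\cR$ be an irreducible curvature system on $V$. We consider $\fA:=\fa^\omega$ as a norm closed subalgebra of $\fo(V^\omega)$ and $\cR^\omega$ as a space of curvature tensors on the Hilbert space $V^\omega$. We have $\fa(\cR^\omega)\subseteq\fA$ and $\fA.\cR^\omega\subseteq\cR^\omega$, so that $\cR^\omega$ is a curvature system. By Lemma~\ref{lem:deRham} and $\cR\neq0$, it has an irreducible subspace $\hV$ that is not orthogonal to $V$. We call $\widehat{\cR}:=\cR^\omega|_{\hV}$ a \emph{hull} of $\cR$ and denote its Lie algebras by $\widehat{\fa}$ and $\widehat{\fh}$. Let $\pi\colon V\to\hV$ be the restriction of the orthogonal projection. For $P\in\cR$, let $\widehat P\in\widehat{\cR}$ be given by the constant sequence.

\begin{lemma}\label{lem:hull}
We have:
\begin{enumerate}
\item[\rm(1)] The map $\pi$ is a positive multiple of an isometric embedding, and $\pi(P(x,y)z)=\widehat P(\pi x,\pi y)\pi z$ for all $P\in\cR$.
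\item[\rm(2)] $\pi^*\,\widehat{\fh}\,\pi\subseteq\fh$.
\item[\rm(3)] $\widehat{\fa}$ is an ideal of $\fA$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The formula holds because all tensors split along $\hV\oplus\hV^\perp$. The positive operator $\pi^*\pi\neq0$ commutes with $\fa$, hence is a scalar.

(2) If $A\in\widehat{\fa}\subseteq\fA$ is induced by $(A_n)$, then $\pi^*A\pi$ is the weak limit of the $A_n$ along $\omega$. The map $A\mapsto\pi^*A\pi$ is weakly continuous.

(3) This follows from (\ref{eqn:action}), since $P(V^\omega,\hV)\subseteq\widehat{\fa}$ for all $P\in\cR^\omega$.
\end{proof}

For $P\in\widehat{\cR}$ and $x,y\in\hV$, the operator $P(\cdot,x)y$, extended by zero to $V^\omega$, is internal. Its eigenvectors for non-zero eigenvalues lie in $\hV$.

\subsection{The Holonomy Group of a Riemannian Manifold}

Let $M$ be a Riemannian manifold with Levi-Civita connection $\nabla$ and curvature $R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$. Fix $b\in M$ and put $V:=T_bM$. The \emph{restricted holonomy group} $\Hol_0\leq O(V)$ consists of the parallel transports along null-homotopic piecewise smooth loops at $b$. For a piecewise smooth path $\gamma$ starting at $b$, let $R_\gamma$ be the curvature tensor at its endpoint, transported back to $V$. Let $\cR_M$ be the norm closed span of all $R_\gamma$. We need the following elementary form of the Ambrose--Singer Theorem.

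\begin{lemma}\label{lem:AS}
The space $\cR_M$ is a curvature system. If $\fh$ is its holonomy algebra, then $\Hol_0$ and $\langle\exp\fh\rangle$ have the same strong closure in $O(V)$. In particular, $\Hol_0$ and $\fh$ have the same closed invariant subspaces.
\end{lemma}
\begin{proof}
Parallel transport solves a linear differential equation in a Banach algebra, so that its variation formula holds in the operator norm: For a piecewise smooth homotopy $\gamma(s,t)$ of loops at $b$, with transport $\tau$ along $\gamma_{s,t}:=\gamma(s,\cdot)|_{[0,t]}$, the holonomy $g(s)$ satisfies
$$g(s)^{-1}g'(s)\ =\ \int_0^1R_{\gamma_{s,t}}(\tau^{-1}\partial_t\gamma,\tau^{-1}\partial_s\gamma)\,dt.$$
Applied to small parallelograms at the end of a path $\gamma$, it shows that each $R_\gamma(x,y)$ is the right derivative at $0$ of a curve $c$ in $\Hol_0$ with $c(0)=\id$. Since $\cR_M$ is closed and $\Hol_0$-invariant, it is a curvature system. Moreover, $\exp R_\gamma(x,y)=\lim_nc(1/n)^n$. By the Trotter Product Formula, the norm closure of $\Hol_0$ thus contains $\exp\overline{\fa}$, where $\overline{\fa}$ is the norm closure of $\fa$. Conversely, the variation formula exhibits each element of $\Hol_0$ as a norm limit of products of elements of $\exp\overline{\fa}$.

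It remains to note that $\exp$ is strongly continuous on $\fo(V)$. In fact, every bounded continuous function is strongly continuous on the self-adjoint operators (cf.\ \cite{Kap51}).
\end{proof}

\section{Classification of Holonomy Groups and Symmetric Spaces}

The first three subsections determine the holonomy algebras of the irreducible curvature systems that are not symmetric. The fourth, which is independent of them, treats Lie triple systems. The last one draws the geometric conclusions.

\subsection{Non-Transitive Curvature Systems}

\begin{lemma}\label{lem:invariant}
Let $\cR$ be a curvature system and $X\subseteq V$ a closed subspace with $P(X,V)X\subseteq X$ for all $P\in\cR$. Then $X$ is $\fa$-invariant.
\end{lemma}
\begin{proof}
Put $Y:=X^\perp$ and fix $x\in X$ and $P\in\cR$. We have to show that $P(x,Y,V,V)=0$. By assumption and pair symmetry, $P(x,Y,X,V)=0$. It thus suffices to prove that the trilinear form $\varphi:=P(x,\cdot,\cdot,\cdot)$ vanishes on $Y^3$. This form is skew in its last two arguments and its cyclic sum is zero.

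Let $T$ be the closure of the projection of $\fa x$ to $Y$, and $N:=Y\cap T^\perp$. For $A\in\fa$ and $a,b\in Y$, the assumption applied to $A.P$ gives $(A.P)(x,a,x,b)=0$. If $t$ is the $Y$-component of $Ax$, this reads $P(t,a,x,b)+P(x,a,t,b)=0$. Hence
\begin{equation}\label{eqn:phi}
\varphi(b,t,a)\ =\ -\varphi(a,t,b)\qquad\text{for all }t\in T,\ a,b\in Y.
\end{equation}
Since $N\subseteq N_x$, we have $\varphi(N,Y,Y)=0$. By (\ref{eqn:phi}), $\varphi(Y,T,N)$ and $\varphi(Y,N,T)$ vanish, and by the cyclic identity so does $\varphi(Y,N,N)$. On $T^3$, the form $\varphi$ is alternating by (\ref{eqn:phi}), so that the cyclic identity gives $3\varphi=0$.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $\cR$ be an irreducible curvature system and $0\neq w\in V$. Then every tensor in $\fa.\cR$ vanishes on $(N_w)^4$.
\end{lemma}
\begin{proof}
An operator $A\in\fa$ with $Aw=0$ preserves $N_w$, because $ABw=[A,B]w$ for $B\in\fa$. For $P\in\cR$ and $z,z'\in N_w$, the Bianchi identity and (\ref{eqn:normal}) give $P(z,z')w=0$. Therefore
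\begin{equation}\label{eqn:geodesic}
P(N_w,N_w)N_w\subseteq N_w\qquad\text{and}\qquad P(w,V)N_w\subseteq N_w^\perp,
\end{equation}
the second inclusion by pair symmetry. Put
\begin{align*}
\fb&:=\{A\in\fa\colon A.Q\text{ vanishes on }(N_w)^4\text{ for all }Q\in\cR\},\\
X&:=\{x\in V\colon P(x,V)\subseteq\fb\text{ for all }P\in\cR\}.
\end{align*}
As $\cR$ is an $\fa$-module, $\fb$ is a subalgebra of $\fa$. It is norm closed in $\fa$, so that $X$ is closed. By (\ref{eqn:action}), $X$ is $\fb$-invariant. In particular, $P(X,V)X\subseteq X$, so that $X$ is $\fa$-invariant by Lemma~\ref{lem:invariant}.

For $A\in P(w,V)$ and $z_i\in N_w$, each of the four terms of $(A.Q)(z_1,\dots,z_4)$ vanishes by (\ref{eqn:geodesic}). Thus $w\in X$. Irreducibility gives $X=V$, i.e., $\fb=\fa$.
\end{proof}

\begin{proposition}\label{prop:simons}
Let $\widehat{\cR}$ be a hull of an irreducible curvature system $\cR$. If $\widehat{\fh}$ is not transitive, then $\widehat{\cR}$ and $\cR$ are symmetric.
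\end{proposition}
\begin{proof}
There are orthonormal vectors $x,y\in\hV$ with $y\in N_x$. Consider the curvature system $\cS:=\spann(\widehat{\fa}.\widehat{\cR})$. For $Q\in\cS$, put
$$Su:=Q(u,x)x\qquad\text{and}\qquad Tu:=Q(u,x)y=Q(u,y)x,$$
where the last equality follows from $Q(x,y)=0$. Both operators are self-adjoint. For $A\in\widehat{\fa}$, we also have $(A.Q)(x,y)=0$ and hence $Q(Ax,y)=Q(Ay,x)$. Taking $A=Q(u,x)$ and evaluating at $x$, we obtain $TSu=STu$.

Suppose that $S\neq0$. Then the joint spectrum of $S$ and $T$ contains a point $(\lambda,\mu)$ with $\lambda\neq0$. By saturation, there is a unit vector $u\in\hV$ with $Su=\lambda u$ and $Tu=\mu u$. Put $w:=\lambda y-\mu x\neq0$. We have $x\in N_w$ by (\ref{eqn:normal}). The operator $Q(u,x)$ annihilates $w$, hence preserves $N_w$, and it maps $x$ to $\lambda u$. Thus $u\in N_w$, and Lemma~\ref{lem:normal} gives $\lambda=Q(u,x,x,u)=0$, a contradiction.

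Consequently, $Q(x,\hV)x=0$ for all $Q\in\cS$. Lemma~\ref{lem:invariant}, applied to $\cS$ and $\RR x$, shows that $\fa(\cS)x=0$. By (\ref{eqn:action}), $\fa(\cS)$ is an ideal of $\widehat{\fa}$, so that its common kernel is $\widehat{\fa}$-invariant and hence equals $\hV$. Thus $\cS=0$. The assertion on $\cR$ follows from Lemma~\ref{lem:hull}(1).
\end{proof}

\begin{remark}
For $\dim V<\infty$, we have $\widehat{\cR}=\cR$ and recover the theorem of Simons.
\end{remark}

\subsection{Tripotents and Frames}

In this subsection, $\fh\leq\fo(V)$ is a weakly closed subalgebra. Then $\fg:=\fh\oplus i\fh$ is a weakly closed $*$-invariant Lie algebra of operators on $V_\CC$ with skew-adjoint part $\fh$. We borrow inner ideals (cf.\ \cite{Ben77}) and tripotents (cf.\ \cite{Loo77} and \cite{Kau81}) from Lie and Jordan theory. Put $\{X,Y,Z\}:=[[X,Y^*],Z]$.

\begin{definition}
A \emph{top space} for $A\in\fh$ is a weakly closed complex subspace $0\neq\fn\subseteq\fg$ on which $\ad(iA)$ acts as a positive scalar and which satisfies
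$$[\fn,\fn]=0\qquad\text{and}\qquad[\fn,[\fn,\fg]]\subseteq\fn.$$
A \emph{tripotent} is an operator $E\neq0$ with $\{E,E,E\}=2E$, so that $E$, $H_E:=[E,E^*]$ and $E^*$ form an $\fsl_2$-triple. Two tripotents are \emph{orthogonal} if their $\fsl_2$-triples commute. A \emph{frame} consists of four pairwise orthogonal tripotents $E_j\in\fg$ such that the eigenvalues of $\ad(\sum_jH_{E_j})$ on $\fg$ lie in $[-2,2]$.
\end{definition}

If $[iA,X]=\theta X$ with $\theta>0$, then $X^k=0$ as soon as $k\theta>2\|A\|$. The elements of a top space are thus nilpotent of bounded order. They also satisfy $(\ad X)^3=0$ on $\fg$.

\begin{lemma}\label{lem:cube}
We have:
\begin{enumerate}
\item[\rm(1)] For each $k$, there is a constant $C$ with $\|X\|^3\leq C\|\{X,X,X\}\|$ for all operators $X$ with $X^k=0$.
\item[\rm(2)] If $X\neq0$ is nilpotent and $\{X,X,X\}=cX$, then $c>0$, so that $X$ is a multiple of a tripotent.
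\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise, there is a nilpotent operator $X\neq0$ on $(V_\CC)^\omega$ that commutes with $[X,X^*]$. By the Kleinecke--Shirokov Theorem (cf.\ \cite{Kle57}), $[X,X^*]$ is then quasinilpotent. Being self-adjoint, it vanishes. Thus $X$ is normal and nilpotent, hence zero.

(2) The number $c$ is non-zero by (1), and it is real as an eigenvalue of $\ad H$ with $H:=[X,X^*]$ self-adjoint. If $c<0$, we may assume $c=-2$. Then $(X^*,H,-X)$ is an $\fsl_2$-triple. A highest weight vector $v\in V_\CC$ of weight $m>0$ gives the contradiction $m\|v\|^2=\langle Hv,v\rangle=-\|Xv\|^2$.
\end{proof}

\begin{lemma}\label{lem:calculus}
If a top space $\fn$ contains an element $X\neq0$ that is not a multiple of a tripotent, then it contains two orthogonal tripotents.
\end{lemma}
\begin{proof}
The product $\{\cdot,\cdot,\cdot\}$ preserves $\fn$ and is symmetric in its outer arguments there. By the Jacobi identity, it makes $\fn$ a real Jordan triple system. The operator $D:=\ad[X,X^*]$ on $B(V_\CC)$ has real spectrum $\sigma$. For a real polynomial $p$ in the variable $t$, put $\Phi(p):=p(D)X\in\fn$. Jordan triple systems are power associative, i.e., $\{D^lX,D^mX,D^nX\}=D^{l+m+n+1}X$ (cf.\ \cite[\S3]{Loo77}). Hence
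\begin{equation}\label{eqn:calculus}
\{\Phi(p),\Phi(q),\Phi(r)\}\ =\ \Phi(tpqr).
\end{equation}
Put $s:=tp^2$ and $m:=(3^n-1)/2$. Cubing $Y:=\Phi(p)$ successively $n$ times leads to $s(D)^mY$. By Lemma~\ref{lem:cube}(1), we get $\|Y\|^{2m+1}\leq C^m\|s(D)^m\|\,\|Y\|$, and the spectral radius formula yields
$$\|\Phi(p)\|^2\ \leq\ C\max_{t\in\sigma}|t|\,p(t)^2.$$
The matrix coefficients of $\Phi$ are therefore complex measures on $\sigma$. Thus $\Phi$ extends to bounded real Borel functions and turns bounded pointwise convergence of sequences into weak convergence. Passing to such limits in one argument at a time, we see that $\Phi$ still has values in $\fn$ and satisfies (\ref{eqn:calculus}).

The cube of $\Phi(1_{\{0\}})$ is zero, so that $\Phi(1_{\{0\}})=0$. For a compact interval $I$ with $0\notin I$, put $E_I:=\Phi(\sqrt{2/|t|}\,1_I)$. With the sign of $I$, we have
$$\{E_I,E_I,\Phi(f)\}\ =\ \pm2\,\Phi(1_If).$$
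In particular, $\{E_I,E_I,E_I\}=\pm2E_I$, and if $E_I=0$, then the measure $\Phi$ vanishes on $I$. By Lemma~\ref{lem:cube}(2), $\Phi$ is concentrated on $(0,\infty)$. It is not concentrated in one point, since $X=\Phi(1)$ is not a multiple of a tripotent. We thus find disjoint intervals $I,I'$ for which $E:=E_I$ and $E':=E_{I'}$ are tripotents. They satisfy $[H_E,E']=0$ and $[E,E']=0$. So $E'$ is a highest weight vector of weight $0$ for the $\fsl_2$-triple of $E$, and $[E^*,E']=0$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Every top space $\fn$ contains a frame or a tripotent that is extremal in $\fg$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:calculus}, $\fn$ contains tripotents. Assume that none is extremal, and let $E$ be one of them. By (\ref{eqn:peirce}), $\fn_E:=[E,[E,\fg]]=\ker(\ad H_E-2)$ is a top space contained in $\fn$. Choose $X\in\fn_E\setminus\CC E$ and put $Y:=E+zX$ with $z\in\CC$. The exterior product $\{Y,Y,Y\}\wedge Y$ is a polynomial in $z$ and $\bar z$ in which $z$ has the coefficient $4X\wedge E+2E\wedge X\neq0$. Hence some $Y$ is not a multiple of a tripotent, and $\fn_E$ contains two orthogonal tripotents.

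Let $E'\in\fn$ be a tripotent orthogonal to $E$. Its $\fsl_2$-triple preserves $\fn_E$, and acts trivially there because $[E',\fn_E]=0$. So in any orthogonal family of tripotents in $\fn$, we may replace one member by two. In this way we obtain four pairwise orthogonal tripotents. Their sum is a tripotent in $\fn$, so that they form a frame (cf.\ Section~\ref{sec:terminology}).
\end{proof}

\begin{proposition}\label{prop:frame}
Assume that $\fh$ is irreducible and satisfies the following condition:
\begin{enumerate}
\item[\rm(T)] There is an infinite-dimensional subspace $\fb\subseteq\fh$ each of whose elements is central in $\fh$ or has a top space.
\end{enumerate}
Then $\fg$ contains a frame.
\end{proposition}
\begin{proof}
Let $\cE$ be the set of all $E\in\fg$ with $[E,[E,\fg]]=\CC E\neq0$. It is invariant under $*$ and under automorphisms. Each $E\in\cE$ satisfies $[B,E]=E$ for some $B\in\fg$, hence is nilpotent and, by Lemma~\ref{lem:cube}(2), a multiple of a tripotent.

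The space $\ff:=\spann\cE$ is an ideal of $\fg$. Indeed, let $E\in\cE$ be a tripotent and $B\in\fg$ an eigenvector of $\ad H_E$. If the eigenvalue is zero, then $[B,E]\in\CC E$ by (\ref{eqn:peirce}). Otherwise $\ad B$ is nilpotent, and $[B,E]$ is a coefficient of the polynomial curve $e^{t\ad B}E$ in $\cE$.

Assume first that $\dim\ff<\infty$. Then the centralizer of $\ff$ has finite codimension in $\fh$. The center of $\fh$ is finite-dimensional by irreducibility. So some non-central $A\in\fb$ commutes with $\ff$. A top space for $A$ does not meet $\cE$, and hence contains a frame by Lemma~\ref{lem:dichotomy}.

Now assume that $\dim\ff=\infty$. By Theorem~\ref{th:CSUW}, $\ff$ is the directed union of the finite-dimensional subalgebras $\fs$ generated by finite $*$-invariant subsets of $\cE$. The real form $\fs\cap\fh$ is a compact Lie algebra, because its inner automorphisms preserve the operator norm. The generators lie in $[\fs,\fs]$, so that $\fs$ is semisimple. Each $E\in\cE\cap\fs$ satisfies $[E,[E,\fs]]=\CC E$ and is thus a long root element of a simple ideal of $\fs$. Each simple ideal contains a generator, so that conversely all its long root elements lie in $\cE$.

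The ranks of these algebras are unbounded. One of them therefore has $32$ mutually orthogonal roots, each long in its simple ideal, with respect to a $*$-invariant Cartan subalgebra. Orthogonal long roots being strongly orthogonal, we obtain pairwise orthogonal tripotents $E_1,\dots,E_{32}\in\cE$.

Let $\fs$ be any member of the directed family that contains them, and choose a Cartan subalgebra of $\fs$ containing all $H_{E_j}$. By (\ref{eqn:peirce}), the $E_j$ are root vectors for mutually orthogonal long roots, with coroots $H_{E_j}$. Call two indices \emph{linked} if their roots belong to the same exceptional simple ideal, or if they belong to the same classical simple ideal and involve a common standard coordinate $\varepsilon_a$. Each index is linked to at most $7$ others in the first case and to at most one other in the second. So there are four pairwise unlinked indices. Let $H$ be the sum of their coroots. Its component in an exceptional ideal is zero or the coroot of a long root. Its component in a classical ideal has only the eigenvalues $0,\pm1$ in the defining representation. Hence the eigenvalues of $\ad H$ on $\fs$ lie in $[-2,2]$.

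There are only finitely many choices of four indices, so that by directedness one choice works for all $\fs$, i.e., on $\ff$. All eigenvectors of $\ad H$ in $\fg$ with non-zero eigenvalue lie in the ideal $\ff$. We have thus found a frame.
\end{proof}

\subsection{Transitive Curvature Systems}

\begin{lemma}\label{lem:three}
Let $\fh\leq\fo(V)$ be weakly closed and transitive, and assume that $\fg=\fh\oplus i\fh$ contains a frame. Then there are non-zero orthogonal projections $p_1,p_2,p_3$ on $V$ with sum $\id$ such that the reflections $\id-2p_1$ and $\id-2p_2$ normalize $\fh$.
\end{lemma}
\begin{proof}
Consider the weights in $\ZZ^4$ of the commuting operators $H_j:=H_{E_j}\in i\fh$ on $\fg$ and on $V_\CC$. Both sets of weights are invariant under sign changes of coordinates. Hence every weight $\beta$ of $\fg$ satisfies $\|\beta\|_1\leq2$.

Complex conjugation exchanges the weight spaces $V_\mu$ and $V_{-\mu}$ of $V_\CC$, so that $V\cap(V_\mu+V_{-\mu})\neq0$. For weights $\mu\neq\pm\nu$, these real spaces are orthogonal. By transitivity, $\mu-\nu$ or $\mu+\nu$ is then a weight of $\fg$. Thus, for any two weights of $V_\CC$,
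\begin{equation}\label{eqn:distance}
\min\{\|\mu-\nu\|_1,\|\mu+\nu\|_1\}\ \leq\ 2.
\end{equation}
Let $S,T\subseteq\{1,2,3,4\}$ be their supports. Changing the signs of $\nu$ on $S\cap T$ so that agreements and disagreements with $\mu$ are as balanced as possible, we obtain
\begin{equation}\label{eqn:support}
|S\setminus T|+|T\setminus S|+2\lfloor|S\cap T|/2\rfloor\ \leq\ 2.
\end{equation}
For $T=S$, this shows $|S|\leq3$. Suppose that $|S|\geq2$ and $l\notin S$. As $H_l\neq0$, some support $T$ contains $l$. Then (\ref{eqn:support}) forces $|S|=2$ and $T=\{j,l\}$ with $j\in S$. So all supports have at most two elements, and those with two elements, if there are any, cover $\{1,2,3,4\}$. By (\ref{eqn:support}), any two of them meet. They therefore have a common element, say $4$.

In any case, we may assume $H_jH_k=0$ for distinct $j,k\leq3$. For weights with $\mu_j\neq0$ and $\nu_k\neq0$, (\ref{eqn:distance}) now gives $|\mu_j|+|\nu_k|\leq2$. Hence $H_1^2,H_2^2,H_3^2$ are mutually orthogonal non-zero projections on $V$, and $\id-2H_j^2=\exp(\pi iH_j)$ normalizes $\fh$. Put $p_1:=H_1^2$, $p_2:=H_2^2$ and $p_3:=\id-p_1-p_2$.
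\end{proof}

\begin{proposition}\label{prop:transitive}
Let $\fh\leq\fo(V)$ be weakly closed and transitive, and assume {\rm(T)}. Then there is an algebra $\DD\cong\RR,\CC$ or $\HH$ of operators on $V$ with
$$\fu_\DD(V)\ \subseteq\ \fh\ \subseteq\ \fu_\DD(V)+\Imag\DD.$$
\end{proposition}
\begin{proof}
Proposition~\ref{prop:frame} and Lemma~\ref{lem:three} provide projections $p_1,p_2,p_3$. In the following, $i,j,k$ are distinct indices. Put $\cM_{ij}:=p_i\fh p_j$. The joint eigenspace decomposition for the two reflections shows that $\fh$ is the direct sum of its block diagonal elements and of the three spaces $\{a-a^*\colon a\in\cM_{ij}\}$. Thus $\cM_{ij}$ is weakly closed and $\cM_{ij}^*=\cM_{ji}$. For $a\in\cM_{ij}$ and $b\in\cM_{jk}$, we have $[a-a^*,b-b^*]=ab-(ab)^*$, so that
\begin{equation}\label{eqn:blocks}
\cM_{ij}\cM_{jk}\ \subseteq\ \cM_{ik}.
\end{equation}
By transitivity, $\cM_{ij}x$ is dense in $p_iV$ for each non-zero $x\in p_jV$.

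The $*$-algebra generated by $\cM_{ik}\cM_{ki}$ has trivial common kernel on $p_iV$, so that its weak closure contains $p_i$. By (\ref{eqn:blocks}), left multiplication by this algebra maps $\cM_{ij}$ into the span of $\cM_{ik}\cM_{kj}$. This span is therefore weakly dense in $\cM_{ij}$. From $\cM_{ik}\cM_{kj}\cM_{ji}\cM_{ij}\subseteq\cM_{ij}$, we now deduce
\begin{equation}\label{eqn:blocks2}
\cM_{ij}\cM_{ji}\cM_{ij}\ \subseteq\ \cM_{ij}.
\end{equation}
Let $\cM$ be the weakly closed associative algebra generated by all $\cM_{ij}$. Any product of at least two blocks that leads from $p_jV$ to $p_iV$ can be shortened by (\ref{eqn:blocks}) or (\ref{eqn:blocks2}). Hence $p_i\cM p_j=\cM_{ij}$. The $*$-algebra $\cM$ contains the $p_i$ and is irreducible by the density of the spaces $\cM_{ij}x$. By the Bicommutant Theorem, $\cM=B_\DD(V)$, where $\DD$ is its commutant.

So $\fh$ contains all elements of $\fu_\DD(V)$ with zero diagonal blocks. Let $F$ be a sum of non-zero $\DD$-subspaces of the three spaces $p_iV$ with $5\leq\dim_\DD F<\infty$. The elements of $\fu_\DD(F)$ with zero diagonal blocks generate a non-central ideal, so that $\fh$ contains the simple commutator algebra of $\fu_\DD(F)$. As $\dim V=\infty$ by (T), the union of these algebras is weakly dense in $\fu_\DD(V)$. This proves the first inclusion.

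The block diagonal elements of $\fh$ normalize each $\cM_{ij}$, and the other summands of $\fh$ lie in $\cM$. Thus $\fh$ normalizes $\cM$ and hence $\DD$. All derivations of the real algebra $\DD$ being inner, the second inclusion follows.
\end{proof}

\begin{theorem}[Classification of holonomy algebras]\label{th:algebraic}
Let $\cR$ be an irreducible curvature system on an infinite-dimensional Hilbert space $V$. If $\cR$ is not symmetric, then its holonomy algebra $\fh$ is $\fo(V)$, $\fu(V)$, $\fsp(V)$ or $\fsp(V)\oplus\fsp(1)$, for a suitable complex or quaternionic structure on $V$.
\end{theorem}
\begin{proof}
Let $\widehat{\cR}$ be a hull. By Proposition~\ref{prop:simons}, $\widehat{\fh}$ is transitive, so that $\widehat{\fa}$ is infinite-dimensional. We apply Proposition~\ref{prop:transitive} first to $\widehat{\fh}$ and then to $\fh$.

To verify (T) for $\widehat{\fh}$, let $A\in\widehat{\fa}$ be non-central. Consider the internal operator $D:=\ad(iA)$ on $\fA_\CC$ and put $\theta:=\|D\|>0$. The operators $e^{itD}$, $t\in\RR$, are isometries. Hence the spectrum of $D$ is real, and its spectral radius is $\theta$ by Sinclair's Theorem (cf.\ \cite{Sin71}). The spectrum is symmetric, since complex conjugation carries $D$ to $-D$. Thus $\theta$ is an approximate eigenvalue, and $\fn:=\ker(D-\theta)$ is non-zero by saturation. It lies in $\widehat{\fa}_\CC$ by Lemma~\ref{lem:hull}(3), and $[\fn,\fn]\subseteq\ker(D-2\theta)=0$.

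For $Y=[E,[E',B]]$ with $E,E'\in\fn$ and $B\in\fA_\CC$, we have
$$e^{-z\theta}e^{zD}Y\ =\ e^{z\theta}[E,[E',e^{zD}B]]\qquad\text{for all }z\in\CC.$$
Because of $\|e^{zD}\|\leq e^{\theta|\Real z|}$, the left side is bounded for $\Real z\geq0$ and the right side for $\Real z\leq0$. By Liouville's Theorem, both are constant, i.e., $Y\in\fn$. The weak closure of $\fn$ is therefore a top space for $A$.

It follows that $\widehat{\fh}$ contains some $\fu_\DD(\hV)$. Let $x,y\in V$ be orthonormal. Then $\pi x$ and $\pi y$ are orthogonal and non-zero, so that $A\pi x=\pi y$ for some $A\in\fu_\DD(\hV)$ of finite rank. By Lemma~\ref{lem:hull}(2), $\pi^*A\pi$ is an element of $\fh$ of finite rank, and $\langle\pi^*A\pi x,y\rangle\neq0$. So the elements of finite rank form a transitive subalgebra $\fb\leq\fh$, which is in particular infinite-dimensional. For non-central $A\in\fb$, the operator $\ad(iA)$ is diagonalizable on $\fh\oplus i\fh$ with a finite symmetric set of real eigenvalues. The eigenspace of the largest one is a top space. Hence Proposition~\ref{prop:transitive} applies to $\fh$.

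It remains to exclude that $\DD=\HH$ and that $\fh$ projects onto a line in $\fsp(1)$. For $n\geq2$, a curvature tensor on $\HH^n$ with values in $\fsp(n)\oplus\fsp(1)$ is the sum of one with values in $\fsp(n)$ and of a multiple of the curvature tensor of $\HH P^n$ (Alekseevskii's Theorem, cf.\ \cite[Sec.~3]{Sal82}). The $\fsp(1)$-components of its values thus vanish or span $\fsp(1)$. Applying this to the restrictions of the $4$-linear forms $P\in\cR$ to finite-dimensional quaternionic subspaces completes the proof.
\end{proof}

\subsection{The Structure of Riemannian Lie Triple Systems}

Let $(V,R)$ be a Riemannian Lie triple system and $\overline{\fa}$ the norm closure of $\fa$. The \emph{standard embedding} $S(V,R):=\overline{\fa}\oplus V$ is the Banach--Lie algebra with the commutator bracket on $\overline{\fa}$ and with $[A,x]:=Ax$ and $[x,y]:=R(x,y)$ (cf.\ \cite[Sec.~2.4]{Klo10}). Note that $(\ad x)^2|_V=J_x$.

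By pair symmetry, there is a well-defined symmetric bilinear form $\beta$ on the subalgebra $\fa\oplus V$ with
$$\beta(u,v)=\langle u,v\rangle,\qquad\beta(\fa,V)=0,\qquad\beta(A,[u,v])=\langle Au,v\rangle.$$
These formulas show that it is invariant. On the complexification, let $*$ be the antilinear anti-automorphism with $A^*=-A$ and $v^*=v$ for $A\in\overline{\fa}$ and $v\in V$. The hermitian form $(a|b):=\beta(a,b^*)$ on $(\fa\oplus V)_\CC$ satisfies
\begin{equation}\label{eqn:adjoint}
([a,b]|c)\ =\ (b|[a^*,c]).
\end{equation}
At this stage, we do not know whether it is definite on $\fa_\CC$.

A hull of an irreducible system $\RR R$ is given by the Riemannian Lie triple system $(\hV,\widehat R)$. The last step of the next proof adapts the second variation argument that is familiar from maxima of the holomorphic sectional curvature.

\begin{proposition}\label{prop:extremal}
Let $(V,R)$ be an irreducible Riemannian Lie triple system. After replacing $R$ by $-R$ if necessary, the Lie algebra $\fs:=S(\hV,\widehat R)_\CC$ contains an extremal element with non-zero component in $\hV_\CC$.
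\end{proposition}
\begin{proof}
Not all Jacobi operators vanish. So we may assume that, for some $x\in\hV$, the spectrum of $J:=J_x$ has maximum $1$. By saturation, $1$ is an eigenvalue. We have
$$\fn\ :=\ \ker(\ad x-1)\ =\ \{u+[x,u]\colon u\in\hV_\CC,\ Ju=u\}$$
and $[\fn,\fn]\subseteq\ker(\ad x-2)=0$.

We claim that $[\fn,[\fn,\fs]]\subseteq\fn$. For $a\in\fs$, write $e^{t\ad x}a=k(t)+u(t)$ with $u(t)\in\hV_\CC$ and $k(t)$ in the other summand. Then $k'=[x,u]$, $u'=[x,k]$ and $u''=Ju$. Let $\Pi_c$ be the spectral projection of $J$ for $(-\infty,c^2]$, where $c>0$. By the Spectral Theorem,
\begin{equation}\label{eqn:growth}
\|\Pi_cu(s)\|+\|\Pi_cu'(s)\|\ \leq\ C_c\,e^{c|s-t|}\big(\|u(t)\|+\|u'(t)\|\big)
\end{equation}
for all $s,t\in\RR$. For $c=1$, this yields $e^{t\ad x}a=O(e^{|t|})$. Now let $a=[n,[n',a']]$ with $n,n'\in\fn$. Then
$$e^{t\ad x}a\ =\ e^{2t}[n,[n',e^{t\ad x}a']]\ =\ O(e^t)\qquad\text{for }t\to-\infty.$$
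Letting $t\to-\infty$ in (\ref{eqn:growth}) with $c<1$, we get $Ju(s)=u(s)$ for all $s$. The decay at $-\infty$ now forces $u(t)=e^tu(0)$ and $k(t)=e^t[x,u(0)]$. Hence $a\in\fn$, as claimed.

For $e=u+[x,u]\in\fn$, (\ref{eqn:adjoint}) gives $(e|e)=2\|u\|^2$, so that $\fn$ is a Hilbert space. On $\fn$, consider $\{a,b,c\}:=[[a,b^*],c]\in\fn$ and $\Psi(a,b,c,d):=(\{a,b,c\}|d)$. By (\ref{eqn:adjoint}), $\overline{\Psi(a,b,c,d)}=\Psi(b,a,d,c)$. As $\fn$ is abelian, $\Psi$ is symmetric in its linear arguments $a,c$, and hence also in its antilinear arguments $b,d$. Put
$$\psi(e)\ :=\ \Psi(e,e,e,e)\ =\ ([e,e^*]\,|\,[e,e^*]).$$
For real $u\neq0$, the element $[e,e^*]=2[[x,u],u]$ lies in $\hV$, and it is non-zero because $([e,e^*]|x)=(e^*|e^*)=2\|u\|^2$. So the supremum $m$ of $\psi$ on the unit sphere of $\fn$ is positive. Now $\psi$ is a polynomial in $u$ and $\bar u$ built from $x$, $\widehat R$ and the scalar product, and $\fn$ is described by the internal equation $Ju=u$. By saturation, $m$ is attained at some unit vector $e\in\fn$.

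The first variation gives $\{e,e,e\}=me$. Thus $e$, $\frac2m[e,e^*]$ and $\frac2me^*$ form an $\fsl_2$-triple with $(\ad e)^3=0$. Let $v\in[e,[e,\fs]]\subseteq\fn$ be orthogonal to $e$. By (\ref{eqn:peirce}), $\{e,e,v\}=mv$. The mean value of $\psi(e+zv)$ over the circle $|z|=r$ is therefore
$$m+4mr^2(v|v)+O(r^4).$$
By maximality, it is at most $m(1+r^2(v|v))^2=m+2mr^2(v|v)+O(r^4)$. Hence $v=0$, so that $[e,[e,\fs]]=\CC e$.
\end{proof}

The following theorem is classical for $\dim V<\infty$, where the three summands are the parts of Euclidean, compact and non-compact type (cf.\ \cite[Ch.~V]{Hel01} and \cite[Sec.~1.1]{Duc15}). It was observed in \cite{Duc15} that a dense increasing union of finite-dimensional subsystems would suffice to extend it.

\begin{theorem}[Splitting Theorem]\label{th:splitting}
Every Riemannian Lie triple system $(V,R)$ has a unique orthogonal decomposition $V=V_0\oplus V_+\oplus V_-$ into closed $\fa$-invariant subspaces, where $V_0=\{x\colon\fa x=0\}$ is the center, $R\geq0$ on $V_+$ and $R\leq0$ on $V_-$.
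\end{theorem}
\begin{proof}
If $J_yv=0$ for all $y$, then $R(v,\cdot,\cdot,\cdot)$ is alternating, hence zero by the Bianchi identity, and $v\in V_0$. So, for any such decomposition, $V_+$ (resp., $V_-$) is the closed span of the spectral subspaces of all Jacobi operators for $(0,\infty)$ (resp., for $(-\infty,0)$). This proves uniqueness. It also shows that $U_\pm\subseteq U'_\pm$ for finite-dimensional subsystems $U\subseteq U'$.

For existence, Lemma~\ref{lem:deRham} allows us to assume that $V$ is irreducible. By Lemma~\ref{lem:hull}(1), it then suffices to prove $\widehat R\geq0$ or $\widehat R\leq0$. With the sign and the notation of Proposition~\ref{prop:extremal}, let $\ff\leq\fs$ be the subalgebra generated by all extremal elements. It is invariant under complex conjugation, under the involution of the standard embedding and under $e^{\ad A}$ for $A\in\widehat{\fa}$. Hence the subsystem $F:=\ff\cap\hV$ is non-zero and $\exp(\widehat{\fa})$-invariant. By irreducibility, it is dense in $\hV$.

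By Theorem~\ref{th:CSUW}, $F$ is the directed union of its finite-dimensional subsystems $U$. The spaces $F_\pm:=\bigcup_UU_\pm$ are mutually orthogonal and $\exp(\widehat{\fa})$-invariant. By irreducibility, one of them is zero. If $F_-=0$, then $\widehat R\geq0$ on each $U$, hence on $\hV$ by continuity. Likewise, $F_+=0$ implies $\widehat R\leq0$.
\end{proof}

\begin{corollary}
A Riemannian symmetric space of nonpositive (resp., nonnegative) sectional curvature has nonpositive (resp., nonnegative) curvature operator.
\end{corollary}
\begin{proof}
If all Jacobi operators are nonpositive (resp., nonnegative), then $V_+=0$ (resp., $V_-=0$).
\end{proof}

\begin{corollary}\label{cor:line}
An irreducible symmetric curvature system $\cR$ is one-dimensional.
\end{corollary}
\begin{proof}
Each non-zero $Q\in\cR$ defines a Riemannian Lie triple system. The group generated by $\exp\fa(\cR)$ preserves $Q$ and hence its decomposition, so that $Q\geq0$ or $Q\leq0$. These conditions divide $\cR\setminus\{0\}$ into two disjoint closed subsets that are exchanged by $Q\mapsto-Q$. Thus $\cR\setminus\{0\}$ is disconnected.
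\end{proof}

\subsection{From Curvature Systems to Riemannian Manifolds}

\begin{theorem}[Holonomy Theorem]\label{th:holonomy}
Let $M$ be an infinite-dimensional Riemannian manifold whose restricted holonomy group $\Hol_0$ acts irreducibly on $V=T_bM$. Then $M$ is locally symmetric, i.e., $\nabla R=0$, or the strong closure of $\Hol_0$ in $O(V)$ is
$$O(V),\qquad U(V),\qquad\Sp(V)\qquad\text{or}\qquad\Sp(V)\Sp(1),$$
for a suitable complex or quaternionic structure on $V$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:AS}, $\cR_M$ is an irreducible curvature system. The four groups are strongly closed in $O(V)$ and, since $\dim V=\infty$, connected in the norm topology. If $\cR_M$ is not symmetric, the assertion thus follows from Theorem~\ref{th:algebraic} and Lemma~\ref{lem:AS}.

Otherwise, $\cR_M=\RR Q$ by Corollary~\ref{cor:line}. Transport $\nabla R$ from any point of $M$ back to $b$. Each tensor $\nabla_vR$ then becomes a norm limit of difference quotients of tensors $R_\gamma$. So $\nabla R$ becomes $\langle a,\cdot\rangle\otimes Q$ for some $a\in V$. The second Bianchi identity says that
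$$\langle a,x\rangle Q(y,z)+\langle a,y\rangle Q(z,x)+\langle a,z\rangle Q(x,y)\ =\ 0\qquad\text{for all }x,y,z\in V.$$
The solutions $a$ of this condition form a closed subspace, which is $\fa$-invariant because $\fa.Q=0$. It is not all of $V$, as we see by taking $Q(y,z)\neq0$ and $a=x\neq0$ orthogonal to $y$ and $z$. Hence it is zero, and $\nabla R=0$.
\end{proof}

\begin{example}
The four groups occur, respectively, for the unit sphere of $\ell^2(\RR)$, for the projective space of $\ell^2(\CC)$, for the hyperk\"ahler quotient of $\ell^2(\HH)$ by the circle of complex scalars at a non-zero level, and for the projective space of $\ell^2(\HH)$. Indeed, the parallel structures on these manifolds force $\Hol_0$ into the respective group. On the other hand, they contain ascending chains of totally geodesic submanifolds $S^n$, $\CC P^n$, $T^*\CC P^n$ (with the metric of \cite{Cal79}) and $\HH P^n$ whose tangent spaces at a base point have dense union. The holonomy groups of these submanifolds are $SO(n)$, $U(n)$, $\Sp(n)$ and $\Sp(n)\Sp(1)$. Their elements extend to elements of $\Hol_0$, which gives strong density.
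\end{example}

In the last theorem, we use the notation of \cite{Duc15}. The superscript $2$ marks a classical group of Hilbert--Schmidt perturbations of the identity, and a \emph{Hilbert product} of pointed metric spaces consists of the families whose distances to the base points are square summable.

\begin{theorem}[Classification of Riemannian symmetric spaces]\label{th:cartan}
Every 1-connected Riemannian symmetric space $M$ is isometric to a product $V_0\times M_+\times M_-$, where $V_0$ is a Hilbert space and $M_+$ and $M_-$ are 1-connected Riemannian symmetric spaces without flat factor that satisfy $R\geq0$ and $R\leq0$, respectively.

If $M$ is separable, then it is a Hilbert product of a Hilbert space and of irreducible factors. Each of these is finite-dimensional or homothetic to one of the spaces
\begin{gather*}
\GL^2_\infty(\RR)/O^2(\infty),\qquad\GL^2_\infty(\CC)/U^2(\infty),\qquad U^{*2}(\infty)/\Sp^2(\infty),\\
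O^2(p,\infty)/(O^2(p)\times O^2(\infty)),\qquad U^2(p,\infty)/(U^2(p)\times U^2(\infty)),\\
\Sp^2(p,\infty)/(\Sp^2(p)\times\Sp^2(\infty)),\qquad O^{*2}(\infty)/U^2(\infty),\\
\Sp^2_\infty(\RR)/U^2(\infty),\qquad O^2_\infty(\CC)/O^2(\infty),\qquad\Sp^2_\infty(\CC)/\Sp^2(\infty)
\end{gather*}
with $1\leq p\leq\infty$, or to the 1-connected dual of one of them.
\end{theorem}
\begin{proof}
Since $\nabla R=0$, the pair $(T_bM,R)$ is a Riemannian Lie triple system. Decompose it by Theorem~\ref{th:splitting}. The summands $V_\pm$, with the bracket $-R(x,y)z$, have trivial center. By \cite[Sec.~3.4]{Klo10}, their standard embeddings are integrable to 1-connected symmetric Lie groups $(G_\pm,\sigma)$, and $M_\pm:=G_\pm/(G_\pm^\sigma)_0$ are 1-connected symmetric spaces with Lie triple systems $V_\pm$. The isotropy groups act orthogonally on $V_\pm$. Hence the $M_\pm$ are Riemannian symmetric spaces with curvature tensors $R|_{V_\pm}$.

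Now $M$ and $V_0\times M_+\times M_-$ are 1-connected Riemannian symmetric spaces with the same curvature tensor. They are locally isometric by Cartan's Theorem, and therefore isometric (cf.\ \cite[Sec.~3.1]{Duc15}). For separable 1-connected spaces with $R\leq0$ or $R\geq0$, the second assertion is Duchesne's classification (cf.\ \cite[Sec.~1.2 and 1.3]{Duc15}). We apply it to $M_-$ and $M_+$.
\end{proof}

\end{document}
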